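\documentclass[11pt, letterpaper, reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{MainTheorem}{Theorem}
\renewcommand{\theMainTheorem}{\Alph{MainTheorem}}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Corollary}[Proposition]{Corollary}

\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}

\begin{document}

\title{Conservation laws from Whitney to blow-up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Does a strictly convex entropy protect a strictly hyperbolic system of conservation laws in one space dimension from blow-up of the total variation, or from non-uniqueness? We show that it does neither. For one fixed, nearly linear system we construct smooth compactly supported data of arbitrarily small amplitude, whose solution leaves $BV$ in finite time and then continues in a continuum of ways. All continuations conserve entropy, contain no shocks, and are continuous in time with values in $L^1$. At finite amplitude, the same happens for a system that is genuinely nonlinear on a convex domain.

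The proofs adapt the Whitney-to-Nash strategy of Faifman and Hofst\"atter. We prescribe the solutions first, embed the manifold of their states in a space of high dimension, and obtain the flux from an extension theorem.
\end{abstract}

\maketitle

\section{Introduction and results}\label{sec:intro}

Consider the Cauchy problem
\begin{equation}\label{eq:cl}
u_t+f(u)_x=0,\qquad u(0,\cdot)=u_0,\qquad u(t,x)\in\R^m,\quad x\in\R.
\end{equation}
By a \emph{system} we always mean a triple $\cS=(f,\eta,q)$ of smooth maps on $\R^m$ such that $dq=\nabla\eta\cdot df$, and $D^2\eta$ lies between two positive multiples of the identity. The functions $\eta$ and $q$ are the entropy and the entropy flux. An \emph{entropy solution} is a bounded weak solution of \eqref{eq:cl} with
\begin{equation}\label{eq:entropy}
\eta(u)_t+q(u)_x\leq0
\end{equation}
in the sense of distributions, initial datum included. The system is \emph{strictly hyperbolic} on a set if $Df$ has $m$ distinct real eigenvalues there. It is \emph{genuinely nonlinear} if, moreover, the derivative of each eigenvalue along its own eigenvector is nowhere zero.

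For data of small total variation, strictly hyperbolic systems are well understood. Solutions exist globally and their variation stays small \cite{Glimm,BianchiniBressan}, and they are unique in the small $BV$ class under the usual admissibility conditions on shocks \cite{BressanDeLellis}. For genuinely nonlinear systems of two equations, Glimm and Lax \cite{GlimmLax} showed that small amplitude suffices for existence and for $BV$ bounds. We refer to \cite{Dafermos} for the general theory.

Outside this regime, two basic questions concern strictly hyperbolic systems with a convex entropy; see the survey \cite{BressanSurvey} and the introduction of \cite{BCZ}. Can the total variation of an entropy solution blow up in finite time? And are bounded entropy solutions unique, at least when their amplitude is small and their shocks are admissible?

Joly, M\'etivier and Rauch \cite{JMR} showed that resonance can amplify the variation of a small solution by an arbitrarily large finite factor. Jenssen \cite{Jenssen} and Baiti--Jenssen \cite{BaitiJenssen} found solutions that blow up, for systems without a strictly convex entropy. Bressan, Chen and Zhang \cite{BCZ} obtained blow-up for approximate solutions of the $p$-system. Convex integration has produced non-unique solutions of infinite variation in one dimension \cite{Krupa,CVY}, but these are not required to satisfy \eqref{eq:entropy}. Non-uniqueness in the presence of \eqref{eq:entropy} is known for large shocks \cite{Sever}, for nonclassical shocks \cite{LeFloch}, and in several space dimensions \cite{DLS}. To our knowledge, both questions have remained open.

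One construction answers both. Recall that an approximate jump point of $u$ is a point at which the blow-ups of $u$ converge in $L^1_{\mathrm{loc}}$ to two different constants on two half-planes. The shock conditions of Lax and Liu are imposed at such points only.

\begin{Definition}\label{def:branching}
Let $\cS$ be a system and $\cU\subset\R^m$ an open set containing $0$. We call $u_0\in C_c^\infty(\R,\cU)$ a \emph{branching datum in $\cU$} if there are a parabola $P=\{t=1+cx^2\}$, $c>0$, and compactly supported entropy solutions $u^y$, $y\in\R$, on $[0,2]\times\R$, with datum $u_0$ and values in a compact subset of $\cU$, such that:
\begin{enumerate}
\item each $u^y$ is smooth off $P$, lies in $C([0,2];L^1(\R))$, has no approximate jump points, and satisfies \eqref{eq:entropy} with equality;
\item $\TV(u^y(t,\cdot))\to\infty$ as $t\uparrow1$, and $\TV(u^y(t,\cdot))=\infty$ for $1\leq t\leq2$;
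\item for $y\neq y'$, the solutions $u^y$ and $u^{y'}$ agree below $P$ and differ at every point above $P$.
\end{enumerate}
\end{Definition}

\begin{MainTheorem}\label{mthm:small}
There is a system on $\R^{41}$, strictly hyperbolic at every state, which has a branching datum in every open ball centered at the origin. Its flux is linear outside a compact set, and $Df$ can be taken as uniformly close as we wish to a constant diagonal matrix with distinct entries.
\end{MainTheorem}

Thus small amplitude cannot replace small variation in the theory of strictly hyperbolic systems, even for smooth data and in the presence of a convex entropy. The system in Theorem~\ref{mthm:small} is not genuinely nonlinear. Our second result shows that genuine nonlinearity by itself is no remedy.

\begin{MainTheorem}\label{mthm:gnl}
There are a system on $\R^{369}$ and an open convex set $\cU\ni0$, such that the system is strictly hyperbolic and genuinely nonlinear on $\cU$ and has a branching datum in $\cU$.
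\end{MainTheorem}

The blow-up cannot be avoided by choosing another solution. Indeed, weak--strong uniqueness (Theorem~\ref{thm:weakstrong}) gives at once

\begin{Corollary}
For the data in Theorems~\ref{mthm:small} and \ref{mthm:gnl}, every entropy solution equals $u^0$ for $t<1$. In particular, no entropy solution belongs to $L^\infty((0,1);BV(\R))$.
\end{Corollary}

Let us be clear about the scope of these results. The systems are large and are built for the purpose. We prove nothing about two or three equations, or about gas dynamics. Nor do we obtain genuine nonlinearity and arbitrarily small amplitude in the same system.

\medskip

Our starting point is the Nash-type theorem of Faifman and Hofst\"atter \cite{FH} for valuations. They embed a compact manifold so that no direction is tangent to it at two different points. A field of valuations that varies from point to point is then prescribed consistently on a submanifold of the grassmannian, and a Whitney-type theorem extends it to a single translation-invariant valuation.

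A conservation law is translation-invariant in the same sense: the flux depends on $(t,x)$ only through the state. Every map $w(t,x)$ satisfies $U_t+F_x=0$ with $U=w_x$ and $F=-w_t$, and the pair $(U,F)$ is the Gauss map of the graph of $w$. If $U$ is an embedding, then $F$ is a function of $U$. The following Whitney problem asks that the entropy come along.

A \emph{field of states} on a manifold $\Sigma$ is a smooth map
\[
\Theta=(U,F,H,Q):\Sigma\to\R^m\times\R^m\times\R\times\R.
\]
A system \emph{induces} $\Theta$ on a subset of $\Sigma$ if $(F,H,Q)=(f,\eta,q)\circ U$ there. A \emph{relation} of $(U,F)$ is a pair $(Y,Z)\in T\Sigma\oplus T\Sigma$ with $dU(Y)+dF(Z)=0$, and likewise for $(H,Q)$. If $\Theta$ is induced on $\Sigma$, then every relation of $(U,F)$ is a relation of $(H,Q)$. This is our compatibility condition.

\begin{Definition}\label{def:compatible}
A smooth family $\Theta_\delta$, $\delta\in\R$, of fields of states is \emph{compatible} if $U_0$ is an embedding, and there are subbundles $\cR_\delta\subset T\Sigma\oplus T\Sigma$, depending smoothly on $\delta$, such that
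\begin{itemize}
\item the elements of $\cR_\delta$ are relations of both $(U_\delta,F_\delta)$ and $(H_\delta,Q_\delta)$;
\item every relation of $(U_0,F_0)$ lies in $\cR_0$.
\end{itemize}
\end{Definition}

For $\psi\in C^\infty(\R^m)$, we write $\cS_\psi=(\nabla\psi,\frac12|u|^2,u\cdot\nabla\psi-\psi)$ for the associated symmetric system.

\begin{MainTheorem}\label{mthm:whitney}
Let $\Theta_\delta$ be a compatible family on $\Sigma$ such that $\cS_\psi$ induces $\Theta_0$, and let $K\subset\Sigma$ be compact. Then for small $\delta$ there are systems $\cS_\delta$, depending smoothly on $\delta$, that induce $\Theta_\delta$ on $K$. Moreover $\cS_0=\cS_\psi$, and $\cS_\delta=\cS_\psi$ outside a compact set independent of $\delta$.
\end{MainTheorem}

Our last result is a by-product. For two genuinely nonlinear equations, under standard hypotheses, periodic solutions decay \cite{GlimmLax} and bounded sequences of entropy solutions are precompact \cite{DiPerna83}. Both properties fail for larger systems. Time-periodic solutions of the full Euler system, which has a linearly degenerate field, were constructed by Temple and Young \cite{TempleYoung}.

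\begin{MainTheorem}\label{mthm:periodic}
There is a symmetric system, strictly hyperbolic and genuinely nonlinear on an open convex set $\cU$, with a nonconstant smooth solution $u:\R^2\to\cU$ that is periodic in both $t$ and $x$. In particular, the bounded sequence of entropy solutions $u(kt,kx)$ has no subsequence converging in $L^1_{\mathrm{loc}}$.
\end{MainTheorem}

\subsection*{Proof ideas and organization of the article}
Section~\ref{sec:bg} collects the results that we quote. The two main ingredients, in Sections~\ref{sec:extension} and \ref{sec:nash}, are independent of each other, and are combined in Section~\ref{sec:blowup}.

Besides \cite{FH}, we are indebted to earlier constructions in which the equation is fitted to a prescribed solution. These include the singular minimizers of \v Sver\'ak--Yan \cite{SverakYan} and Mooney--Savin \cite{MooneySavin}, and Tao's blow-up for defocusing wave systems \cite{Tao}.

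\subsubsection*{Extension of systems -- proof of Theorem~\ref{mthm:whitney}}
We first solve a linear algebraic equation for the entropy variable $\nabla\eta$ along $\Sigma$, much as one inverts the linearized problem in Nash's embedding theorem. In this variable a system is given by two scalar potentials, as Godunov observed \cite{Godunov}, and it remains to extend their $1$-jets.

\subsubsection*{Blow-up and branching -- proof of Theorems~\ref{mthm:small} and \ref{mthm:gnl}}
We take linear waves of distinct speeds whose profiles drift, at rate $\delta$, towards ever higher frequencies. Speeds and frequencies lie in $\Z[\sqrt2]$, so that multiplication by a unit of this ring turns the entire cascade into a compact manifold of states. Closing a cascade by means of a quadratic unit is familiar from logarithmic lattice models of turbulence \cite{CM}. A generic choice of profiles embeds the manifold, and Theorem~\ref{mthm:whitney} supplies the nonlinearity.

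The frequency becomes infinite along a parabola. Beyond it the cascade runs backwards, with an arbitrary phase $y$. Since the nonlinearity tends to zero with $\delta$, infinitely many shrinking copies fit into one smooth flux.

\subsubsection*{Genuine nonlinearity -- proof of Theorems~\ref{mthm:gnl} and \ref{mthm:periodic}}
We add variables that vanish on our solutions but tilt all the eigenvectors. A large cubic term in the new variables then makes every field genuinely nonlinear.

\section{Background and preparations}\label{sec:bg}

In this section we state two classical theorems and prove a general position lemma.

\subsection{Systems and their solutions}
The first theorem is local existence for symmetrizable systems.

\begin{Theorem}[\cite{Kato}, {\cite[Ch.~2]{Majda}}]\label{thm:local}
Let $\cS$ be a system, and let $\mathcal C\ni0$ be a compact subset of the interior of a compact convex set $\mathcal C'\subset\R^m$. For every $A>0$ there is $T_0>0$ such that each $g\in C_c^\infty(\R,\mathcal C)$ with $\|g\|_{H^2}\leq A$ is the datum of a smooth, compactly supported solution on $[0,T_0]\times\R$ with values in $\mathcal C'$.
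\end{Theorem}

The second is weak--strong uniqueness, due to Dafermos and DiPerna.

\begin{Theorem}[{\cite[Ch.~5]{Dafermos}}]\label{thm:weakstrong}
Let $\cS$ be a system and $\mathcal C'\subset\R^m$ compact and convex. There is $s>0$ with the following property. If an entropy solution and a Lipschitz solution on $\{0\leq t\leq T,\ \alpha+st\leq x\leq\beta-st\}$ take values in $\mathcal C'$ and have the same datum on $[\alpha,\beta]$, then they agree almost everywhere.
\end{Theorem}

Strict hyperbolicity and genuine nonlinearity on a compact set persist under $C^2$-small perturbations of $f$. For $\cS_\psi$, the derivative of a simple eigenvalue along its unit eigenvector $e$ equals $D^3\psi(e,e,e)$. For a diagonal matrix $\Lambda$, we write $\cS_\Lambda=(\Lambda u,\frac12|u|^2,\frac12\Lambda u\cdot u)$ for the linear system.

\subsection{General position}
Strict hyperbolicity allows only one scalar wave for each speed. We will therefore need the following form of the dimension count behind Whitney's embedding theorem.

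\begin{Lemma}\label{lem:generic}
Let $\cG$ be a finite-dimensional vector space, $M$ a manifold of dimension $d$, and $L_1,\dots,L_n:M\to\cG^*$ smooth maps. Suppose that at each point at least $d+1$ of the $L_j$ are nonzero. Then for almost every $(G_1,\dots,G_n)\in\cG^n$, the functions $z\mapsto L_j(z)(G_j)$ have no common zero.
\end{Lemma}
\begin{proof}
Cover $M$ by finitely many open sets $M'$, on each of which a fixed collection of $d+1$ of the $L_j$ is nowhere zero. The corresponding $d+1$ equations cut out a submanifold of $M'\times\cG^n$ of dimension $\dim\cG^n-1$. Its projection to $\cG^n$ has measure zero.
\end{proof}

\section{Extension from compact submanifolds}\label{sec:extension}

We first prove Theorem~\ref{mthm:whitney}. We then show that a linear system, restricted to a suitable submanifold, has a genuinely nonlinear extension.

\subsection{Proof of Theorem~\ref{mthm:whitney}}
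We work on a relatively compact neighborhood of $K$, and $\delta$ is small throughout.

\textsl{Step 1.} We find $v_\delta$, with values in $\R^m$ and smooth in $\delta$, such that
\begin{equation}\label{eq:entropyvar}
v_\delta\cdot dU_\delta=dH_\delta,\qquad v_\delta\cdot dF_\delta=dQ_\delta,\qquad v_0=U_0.
\end{equation}
By compatibility, the expressions
\[
\Gamma_\delta(Y,Z)=dU_\delta(Y)+dF_\delta(Z),\qquad \gamma_\delta(Y,Z)=dH_\delta(Y)+dQ_\delta(Z)
\]
descend to $(T\Sigma\oplus T\Sigma)/\cR_\delta$. On this quotient $\Gamma_0$ is fiberwise injective, and hence so is $\Gamma_\delta$. At each point, the equation $v\cdot\Gamma_\delta=\gamma_\delta$ therefore defines a nonempty affine subspace of $\R^m$, which varies smoothly with $\delta$ and with the point. Let $v_\delta$ be its point nearest to $U_0$. Since $\cS_\psi$ induces $\Theta_0$, the vector $U_0$ itself solves the equation at $\delta=0$. This gives \eqref{eq:entropyvar}.

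\textsl{Step 2.} We extend the potentials, dropping the index $\delta$ where possible. Put
\begin{align*}
\Phi&=v\cdot U-H-\tfrac12|v|^2,& U'&=U-v,\\
\Psi&=v\cdot F-Q-\psi(v),& F'&=F-\nabla\psi(v).
\end{align*}
All four vanish at $\delta=0$, and \eqref{eq:entropyvar} gives
\begin{equation}\label{eq:jets}
d\Phi=U'\cdot dv,\qquad d\Psi=F'\cdot dv.
\end{equation}
As $U_0$ is an embedding, it has a smooth left inverse $\pi_0$, defined on a tubular neighborhood of its image. The map $\pi_0\circ v_\delta$ is $C^1$-close to the identity near $K$. Hence $\pi_\delta=(\pi_0\circ v_\delta)^{-1}\circ\pi_0$ is defined on a fixed neighborhood $\mathcal N$ of $U_0(K)$, and $\pi_\delta\circ v_\delta$ is the identity on $K$. Take $\chi\in C_c^\infty(\mathcal N)$ equal to $1$ near $U_0(K)$. For $p\in\R^m$, writing $\xi=\pi_\delta(p)$, set
\begin{align*}
\varphi_\delta(p)&=\tfrac12|p|^2+\chi(p)\big[\Phi(\xi)+U'(\xi)\cdot(p-v(\xi))\big],\\
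\psi_\delta(p)&=\psi(p)+\chi(p)\big[\Psi(\xi)+F'(\xi)\cdot(p-v(\xi))\big].
\end{align*}
When we differentiate at a point $p=v(\xi)$ with $\xi\in K$, the terms containing $d\pi_\delta$ cancel by \eqref{eq:jets}. Thus on $K$,
\begin{equation}\label{eq:potentials}
\begin{aligned}
\varphi_\delta(v)&=v\cdot U-H,&\qquad\nabla\varphi_\delta(v)&=U,\\
\psi_\delta(v)&=v\cdot F-Q,&\nabla\psi_\delta(v)&=F.
\end{aligned}
\end{equation}

\textsl{Step 3.} The Hessian of $\varphi_\delta$ is uniformly close to the identity. So $\nabla\varphi_\delta$ is a diffeomorphism of $\R^m$, equal to the identity off the support of $\chi$. For $u=\nabla\varphi_\delta(p)$, define
\[
f_\delta(u)=\nabla\psi_\delta(p),\qquad \eta_\delta(u)=p\cdot u-\varphi_\delta(p),\qquad q_\delta(u)=p\cdot f_\delta(u)-\psi_\delta(p).
\]
Then $\nabla\eta_\delta=p$, $D^2\eta_\delta=(D^2\varphi_\delta)^{-1}$ and $dq_\delta=p\cdot df_\delta$, so this is a system. It induces $\Theta_\delta$ on $K$ by \eqref{eq:potentials}. It equals $\cS_\psi$ when $\delta=0$, and off the support of $\chi$.\qed

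\subsection{Genuinely nonlinear extensions}

\begin{Proposition}\label{prop:gnl}
Let $\Lambda=\diag(\lambda_1,\dots,\lambda_m)$ have distinct entries, let $B\subset\R^m$ be an open ball, and let $U:\Sigma\to\R^m$ be smooth. Suppose that the coordinates of $U$ split into three groups, each of which is a proper embedding of $\Sigma$. Then there are $\psi\in C^\infty(\R^m\times\R^{2m})$ and $r>0$ such that:
\begin{enumerate}
\item $\psi(v,z)$ and $\frac12\Lambda v\cdot v$ have the same value and gradient on $U(\Sigma)\times\{0\}$;
\item $\cS_\psi$ is strictly hyperbolic and genuinely nonlinear on $\overline B\times\{|z|\leq r\}$.
\end{enumerate}
\end{Proposition}
\begin{proof}
Fix $j$, and take one of the two groups that do not contain $j$. A smooth function on a closed submanifold extends to the ambient space. So on $U(\Sigma)$, the coordinate $v_j$ equals a globally defined smooth function of the coordinates in that group. Subtracting this function from $v_j$, once for each of the two groups, we obtain $g_j,g_{m+j}\in C^\infty(\R^m)$ that vanish on $U(\Sigma)$. Apart from $v_j$, they depend on disjoint sets of variables. Hence everywhere on $\R^m$,
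\begin{equation}\label{eq:disjoint}
\partial_jg_j=\partial_jg_{m+j}=1,\qquad \partial_ig_j\,\partial_ig_{m+j}=0\quad(i\neq j).
\end{equation}
Choose distinct numbers $\mu_1,\dots,\mu_{2m}<\min_j\lambda_j$, and put
\[
\zeta_i(v)=\Big(\frac{\partial_ig_\alpha(v)}{\lambda_i-\mu_\alpha}\Big)_{\alpha=1}^{2m},\qquad C(z)=\sum_{j=1}^mz_j^2z_{m+j}+\kappa\sum_{\alpha=1}^{2m}z_\alpha^3.
\]
For $\kappa=0$, \eqref{eq:disjoint} gives $C(\zeta_i)=(\lambda_i-\mu_i)^{-2}(\lambda_i-\mu_{m+i})^{-1}>0$. We fix $\kappa>0$ so small that $C(\zeta_i)>0$ on $\overline B$ for all $i$. Then $C$ is also positive on the coordinate vectors $e_\alpha$ of $\R^{2m}$. Set
\[
\psi(v,z)=\tfrac12\Lambda v\cdot v+\tfrac12\sum_\alpha\mu_\alpha z_\alpha^2+\epsilon\sum_\alpha z_\alpha g_\alpha(v)+L\,C(z).
\]
Property (1) is immediate.

The Hessian of $\psi$ at $(v,0)$ does not depend on $L$. For $v\in\overline B$, it differs by $O(\epsilon)$ from a diagonal matrix with distinct entries, so its spectrum is simple when $\epsilon$ is small. An eigenvector $(e^v,e^z)$ with eigenvalue $\lambda$ satisfies $(\lambda-\mu_\alpha)e^z_\alpha=\epsilon\nabla g_\alpha\cdot e^v$. Therefore, with the natural orientations, the unit eigenvector with eigenvalue near $\lambda_i$ has $e^z=\epsilon\zeta_i(v)+O(\epsilon^2)$. The one with eigenvalue near $\mu_\alpha$ has $e^z=e_\alpha+O(\epsilon)$.

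Fix $\epsilon>0$ so small that $C(e^z)>0$ for all these eigenvectors and all $v\in\overline B$. Now $D^3\psi(e,e,e)$ is the sum of $6L\,C(e^z)$ and a bounded term independent of $L$. It is thus positive on $\overline B\times\{0\}$ for large $L$. Property (2) follows by continuity.
\end{proof}

\section{Cascades and a Nash-type embedding}\label{sec:nash}

In this section we construct the compatible families to which Theorem~\ref{mthm:whitney} will be applied.

\subsection{The manifold of states}
For $\xi=k+l\sqrt2\in\Z[\sqrt2]$ write $\xi'=k-l\sqrt2$, and for $a=(a_1,a_2)\in\R^2$ put $e_\xi(a)=\exp i(\xi a_1+\xi'a_2)$. Let $\T$ be the quotient of $\R^2$ by the lattice on which all $e_\xi$ equal $1$. The $e_\xi$ are then the characters of the two-torus $\T$.

Each $\lambda\in\Z[\sqrt2]$ acts on $\T$ by $\lambda a=(\lambda a_1,\lambda'a_2)$, and $e_\xi(\lambda a)=e_{\lambda\xi}(a)$. The unit $\rho=3+2\sqrt2$ acts as a hyperbolic automorphism. We form its mapping tori
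\begin{align*}
S&=\big((-\infty,0)\times\T\big)/\{(\tau,a)\sim(\rho\tau,\rho a)\},\\
M&=\big((-\infty,0)\times\T\times\T\big)/\{(\tau,a,b)\sim(\rho\tau,\rho a,\rho b)\}.
\end{align*}
These are closed manifolds of dimensions $3$ and $5$. Each $\lambda\in\Z[\sqrt2]$ defines a map
\[
\pi_\lambda:M\to S,\qquad \pi_\lambda(\tau,a,b)=(\tau,a-\lambda b).
\]

A smooth function of $(\tau,a)$ or $(\tau,a,b)$ has \emph{weight one} if it is multiplied by $\rho$ under the above identification. Such a function is $|\tau|$ times a function on the quotient, and so it is $O(|\tau|)$. Its derivatives in $\tau$, $a_1$ and $b_1$ descend to the quotient. So do the vector fields $|\tau|\partial_\tau$, $|\tau|\partial_{a_1}$ and $|\tau|\partial_{b_1}$. For $G\in C^\infty(S)$ we denote by $\langle G\rangle$ its mean over $\T$, a function of $\tau$ invariant under $\tau\mapsto\rho\tau$.

\begin{Lemma}\label{lem:primitive}
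If $G\in C^\infty(S)$ and $\langle G\rangle=0$, then $G=\partial_{a_1}IG$ for a function $IG$ of weight one.
\end{Lemma}
\begin{proof}
Write $G=\sum_{\xi\neq0}G_\xi(\tau)e_\xi$, and put $IG=\sum_{\xi\neq0}(i\xi)^{-1}G_\xi(\tau)e_\xi$. Since $\xi\xi'$ is a nonzero integer, $|\xi|^{-1}\leq|\xi'|$, and so $IG$ is smooth. It is the only primitive of $G$ with mean zero. The function $\rho^{-1}IG(\rho\tau,\rho a)$ is another such primitive, so the two agree.
\end{proof}

\begin{Lemma}\label{lem:separate}
There is a finite-dimensional space $\cG\subset C^\infty(S)$ of functions of mean zero, a basis of which embeds $S$.
\end{Lemma}
\begin{proof}
Given two points of $S$, choose a smooth $\beta\geq0$ which vanishes near both and has $\langle\beta\rangle>0$ everywhere. Replacing $G$ by $G-\langle G\rangle\beta/\langle\beta\rangle$ makes its mean zero and does not change it near the two points. Hence functions of mean zero separate points and tangent vectors. By compactness, finitely many of them form an immersion, which separates all pairs near the diagonal of $S\times S$. Finitely many more separate the remaining pairs.
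\end{proof}

\subsection{Cascades}
Let $\Sigma=M\times\R^2$, with coordinates $(t,x)$ on the second factor, and let $K=M\times[-1,1]^2$. For $\delta\in\R$, consider the commuting vector fields
\[
T_\delta=\partial_{b_1}+\delta\partial_\tau,\qquad X_\delta=\partial_{a_1}-\delta x\,\partial_\tau.
\]
Let $\cR_\delta\subset T\Sigma\oplus T\Sigma$ be spanned by the pairs $(|\tau|T_\delta,|\tau|X_\delta)$ and $(\partial_t,\partial_x)$.

\begin{Definition}\label{def:cascade}
Let $\Lambda$ be a diagonal matrix, whose entries we call speeds. A \emph{cascade} is a family of fields of states on $\Sigma$ of the form
\begin{align*}
U_\delta&=X_\delta W+\ell,& H_\delta&=c_1+X_\delta\Xi+\tfrac12|\ell|^2,\\
F_\delta&=-T_\delta W+\Lambda\ell,& Q_\delta&=c_2-T_\delta\Xi+\tfrac12\Lambda\ell\cdot\ell.
\end{align*}
Here $W$ and $\Xi$ are functions of $(\tau,a,b)$ of weight one, with values in $\R^m$ and $\R$, while $c_1,c_2\in\R$ and $\ell=x\ell_0-t\Lambda\ell_0$ for some $\ell_0\in\R^m$. We further require that $\cS_\Lambda$ induce $\Theta_0$, that $U_0$ be a proper embedding, and that all relations of $(U_0,F_0)$ lie in $\cR_0$.
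\end{Definition}

A direct sum of cascades, with the entropies and the entropy fluxes added, is a cascade. One may also append coordinates that vanish identically.

\begin{Lemma}\label{lem:compatible}
Every cascade is a compatible family.
\end{Lemma}
\begin{proof}
The fields $T_\delta$ and $X_\delta$ commute and annihilate $\ell$. Hence $T_\delta U_\delta+X_\delta F_\delta=0$ and $T_\delta H_\delta+X_\delta Q_\delta=0$. Next, $X_\delta W$ and $X_\delta\Xi$ do not depend on $t$, while $T_\delta W$ and $T_\delta\Xi$ do not depend on $x$. As $\ell$ is a smooth solution of $\cS_\Lambda$, it follows that $\partial_tU_\delta+\partial_xF_\delta=0$ and $\partial_tH_\delta+\partial_xQ_\delta=0$.
\end{proof}

We come to the embedding theorem.

\begin{Theorem}\label{thm:nash}
For every $N\in\Z$ there is a cascade in $\R^{41}$ whose speeds are distinct and lie in $[N-5,N+13]$.
\end{Theorem}
\begin{proof}
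\textsl{Step 1.} Let $\lambda_1,\dots,\lambda_{36}$ be the numbers $N+k+l\sqrt2$ with integers $0\leq k,l\leq5$. For $G_1,\dots,G_{36}$ in the space $\cG$ of Lemma~\ref{lem:separate}, put $U^j=G_j\circ\pi_{\lambda_j}$. We claim that for almost every choice of the $G_j$:
\begin{itemize}
\item the map $(U^1,\dots,U^{36})$ is injective on $M$;
\item if $Y,Z$ are tangent to $M$ at the same point and $dU^j(Y+\lambda_jZ)=0$ for all $j$, then $(Y,Z)$ is a multiple of $(\partial_{b_1},\partial_{a_1})$.
\end{itemize}
Taking $Z=0$ in the second statement, we see that the map is then an embedding.

Suppose that two points of $M$ have the same image under both $\pi_\lambda$ and $\pi_{\lambda+1}$. We may represent them with the same $\tau$. The differences of their coordinates satisfy $\Delta a=\lambda\Delta b=(\lambda+1)\Delta b$, so the points coincide. Our speeds form $18$ disjoint pairs $\{\lambda,\lambda+1\}$. Thus two distinct points $\xi,\tilde\xi\in M$ make at least $18$ of the functionals $G\mapsto G(\pi_{\lambda_j}\xi)-G(\pi_{\lambda_j}\tilde\xi)$ nonzero on $\cG$. Pairs of distinct points form a manifold of dimension $10$, and Lemma~\ref{lem:generic} gives the first statement.

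For the second, the three components of $d\pi_\lambda(Y+\lambda Z)$ are
\begin{gather*}
Y_\tau+\lambda Z_\tau,\qquad Y_{a_1}+\lambda(Z_{a_1}-Y_{b_1})-\lambda^2Z_{b_1},\\
Y_{a_2}+\lambda Z_{a_2}-\lambda'Y_{b_2}-\lambda\lambda'Z_{b_2}.
\end{gather*}
As polynomials in $(\lambda,\lambda')$, they all vanish precisely when $(Y,Z)$ is a multiple of $(\partial_{b_1},\partial_{a_1})$. Otherwise one of them is a nonzero polynomial of degree at most two in $(k,l)$, and has at most $12$ zeros on our $6\times6$ grid. So at least $24$ of the functionals $G\mapsto dG(d\pi_{\lambda_j}(Y+\lambda_jZ))$ are nonzero on $\cG$. The quotient of $TM\oplus TM$ by the line spanned by $(\partial_{b_1},\partial_{a_1})$ has rank $9$. We apply Lemma~\ref{lem:generic} to its sphere bundle, which has dimension $13$. This proves the claim, and we fix such $G_j$.

\textsl{Step 2.} We add two waves, with speeds $\lambda_{37}=N-1$ and $\lambda_{38}=N-2$, so that the functions $E_j=\frac12\langle G_j^2\rangle$ of $\tau$ satisfy
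\begin{equation}\label{eq:balance}
\sum_{j=1}^{38}E_j=c_1,\qquad \sum_{j=1}^{38}\lambda_jE_j=c_2
\end{equation}
with constants $c_1,c_2$. Take $(c_1,c_2)=L(2,\lambda_{37}+\lambda_{38})$ and solve \eqref{eq:balance} for $E_{37}$ and $E_{38}$. The solutions are $L+O(1)$, hence positive for large $L$. Choose $h\in C_c^\infty(-\infty,0)$ that is positive on $[-\rho,-1]$. The function
\[
G_*=\sum_{n\in\Z}h(\rho^n\tau)\operatorname{Re}e_{\rho^n}(a)
\]
belongs to $C^\infty(S)$, has mean zero, and satisfies $\langle G_*^2\rangle>0$. For $j=37,38$ we put $G_j=(2E_j/\langle G_*^2\rangle)^{1/2}G_*$.

\textsl{Step 3.} Let $\lambda_{39},\lambda_{40},\lambda_{41}$ be $N-3,N-4,N-5$. Let $\ell_0$ have entries $1$ in these three places and $0$ elsewhere. Using Lemma~\ref{lem:primitive}, define
\[
W^j=(IG_j)(\tau,a-\lambda_jb)\quad(j\leq38),\qquad \Xi=\sum_{j=1}^{38}I\big(\tfrac12G_j^2-E_j\big)(\tau,a-\lambda_jb),
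\]
and $W^j=0$ for $j\geq39$. On functions of $(\tau,a-\lambda_jb)$ we have $-T_0=\lambda_jX_0$. Hence
\[
U_0^j=G_j\circ\pi_{\lambda_j}\quad(j\leq38),\qquad U_0^j=x-\lambda_jt\quad(j\geq39),\qquad F_0=\Lambda U_0.
\]
By \eqref{eq:balance}, we also have $H_0=\frac12|U_0|^2$ and $Q_0=\frac12\Lambda U_0\cdot U_0$. So $\cS_\Lambda$ induces $\Theta_0$.

The map $U_0$ is the product of an embedding of $M$ and an injective linear map on $\R^2$, so it is a proper embedding. Finally, let $(Y,Z)$ be a relation of $(U_0,F_0)$. By Step 1, its part tangent to $M$ is a multiple of $(\partial_{b_1},\partial_{a_1})$. Its part tangent to $\R^2$ satisfies $Y_x+\lambda(Z_x-Y_t)-\lambda^2Z_t=0$ for three values of $\lambda$, so it is a multiple of $(\partial_t,\partial_x)$. Thus $(Y,Z)\in\cR_0$.
\end{proof}

\section{Blow-up and branching}\label{sec:blowup}

We now turn cascades into solutions, first on a square and then with compact support. The main theorems follow.

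\subsection{Solutions on a square}
Put $\sigma=t-x^2/2$ and $P_0=\{\sigma=0\}$.

\begin{Proposition}\label{prop:square}
Let $\Theta_\delta$ be a cascade, let $\delta>0$ be small, and suppose that a system induces $\Theta_\delta$ on $K$. Then there are maps $\bar u^y:[-1,1]^2\setminus P_0\to U_\delta(K)$, $y\in\R$, such that:
\begin{enumerate}
\item[(a)] each $\bar u^y$ is smooth off $P_0$, has no approximate jump points, and satisfies $u_t+f(u)_x=0$ and $\eta(u)_t+q(u)_x=0$ in the sense of distributions on the whole open square;
\item[(b)] $|\partial_x\bar u^y|\geq c/|\sigma|-C$ for some constants $c,C>0$;
\item[(c)] for $y\neq y'$, the maps $\bar u^y$ and $\bar u^{y'}$ agree where $\sigma<0$, and differ at every point where $\sigma>0$.
\end{enumerate}
\end{Proposition}
\begin{proof}
Since $\delta$ is small, $U_\delta$ is an injective immersion near $K$. In the coordinates $(\tau,a,b,t,x)$, define
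\[
\iota_y(t,x)=\begin{cases}
\big(\delta\sigma,\ (x,0),\ (t,0),\ t,\ x\big),&\sigma<0,\\
\big(-\delta\sigma,\ (-x,y),\ (-t,0),\ t,\ x\big),&\sigma>0,
\end{cases}
\]
and let $\bar u^y=U_\delta\circ\iota_y$. Below, $\pm$ stands for $+$ where $\sigma<0$ and for $-$ where $\sigma>0$. By the chain rule,
\begin{equation}\label{eq:chain}
d\iota_y(\partial_t)=\pm T_\delta+\partial_t,\qquad d\iota_y(\partial_x)=\pm X_\delta+\partial_x.
\end{equation}

Put $w=\pm W\circ\iota_y$ and $\omega=\pm\Xi\circ\iota_y$. Off $P_0$, \eqref{eq:chain} and Definition~\ref{def:cascade} give
\begin{align*}
\bar u^y&=w_x+\ell,& \eta(\bar u^y)&=c_1+\omega_x+\tfrac12|\ell|^2,\\
f(\bar u^y)&=-w_t+\Lambda\ell,& q(\bar u^y)&=c_2-\omega_t+\tfrac12\Lambda\ell\cdot\ell.
\end{align*}
In particular, $w$ and $\omega$ have bounded derivatives off $P_0$. Both are $O(|\sigma|)$, because $W$ and $\Xi$ have weight one. They therefore extend by zero to Lipschitz functions on the square, and the four identities hold in the sense of distributions. Mixed derivatives commute and $\ell$ solves $\cS_\Lambda$, so both conservation laws in (a) follow.

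The vector field $|\tau|X_\delta$ has no zero on the compact set $K$. Since $U_\delta$ is an immersion and $|\tau|=\delta|\sigma|$, \eqref{eq:chain} gives (b).

If $(-x,y)=(-x,y')$ in $\T$, then $y-y'$ and $\sqrt2(y-y')$ both lie in $2\pi\Z$, so $y=y'$. As $U_\delta$ is injective on $K$, this proves (c).

It remains to exclude a jump at a point $(t_0,x_0)\in P_0$. On the half-plane $\hat t<x_0\hat x$, consider the blow-ups $\bar u^y(t_0+\rho^{-n}\hat t,x_0+\rho^{-n}\hat x)$. We apply the identification defining $M$ a total of $n$ times and use the compactness of $\T$. Along a subsequence, the blow-ups converge locally uniformly to
\[
U_\delta\big(\delta(\hat t-x_0\hat x),\ a_*+(\hat x,0),\ b_*+(\hat t,0),\ t_0,\ x_0\big)
\]
for some $a_*,b_*\in\T$. The $\hat x$-derivative of this limit is nowhere zero. The limit is thus not constant on any open set, and $(t_0,x_0)$ is not an approximate jump point.
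\end{proof}

\begin{Lemma}\label{lem:cutoff}
Let $\cU\ni0$ be open and convex. Suppose that a system has a family $\bar u^y$ satisfying (a)--(c), with values in a compact subset of $\cU$. Then it has a branching datum in $\cU$.
\end{Lemma}
\begin{proof}
Let $\mathcal C\subset\cU$ be a compact convex set containing $0$ and all the values. Let $\mathcal C'\subset\cU$ be a compact convex neighborhood of $\mathcal C$. Choose $\chi\in C_c^\infty((-1,1),[0,1])$ that vanishes for $|x|\leq\frac18$ and equals $1$ for $\frac14\leq|x|\leq\frac34$.

For $0<\epsilon<\frac1{32}$, the functions $\chi\,\bar u^0(-\epsilon,\cdot)$ take values in $\mathcal C$. They are bounded in $H^2$ uniformly in $\epsilon$, because $\sigma\leq-\frac1{128}$ on their supports. By Theorem~\ref{thm:local}, for small $\epsilon$ there is a smooth compactly supported solution $\tilde u:[-\epsilon,\epsilon]\times\R\to\mathcal C'$ with this datum at $t=-\epsilon$. We may assume that $2\epsilon s<\frac18$, with $s$ as in Theorem~\ref{thm:weakstrong}.

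For $|t|\leq\epsilon$, the set $\{\sigma\geq0\}$ lies in $\{|x|<\frac14\}$. So for $\frac14\leq|x|\leq\frac34$, the map $\bar u^y$ is a smooth solution that does not depend on $y$ and agrees with $\tilde u$ at $t=-\epsilon$. By Theorem~\ref{thm:weakstrong}, it equals $\tilde u$ for $\frac38\leq|x|\leq\frac58$. On $[-\epsilon,\epsilon]\times\R$, define $u^y=\bar u^y$ for $|x|\leq\frac12$ and $u^y=\tilde u$ for $|x|\geq\frac12$.

These are compactly supported weak solutions that conserve entropy and have a common smooth datum. They are continuous in time with values in $L^1$ by dominated convergence, since $P_0$ meets each line $\{t=\mathrm{const}\}$ in at most two points. By (b),
\[
\TV(u^y(t,\cdot))\geq\int_{\{0<x<1/2,\ x^2/2>t\}}\frac{c\,dx}{x^2/2-t}-C.
\]
The right-hand side tends to infinity as $t\uparrow0$, and is infinite for $0\leq t\leq\epsilon$. The rescaled solutions $u^y(\epsilon(t-1),\epsilon x)$ satisfy Definition~\ref{def:branching}, with $P=\{t=1+\epsilon x^2/2\}$.
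\end{proof}

\subsection{Proof of Theorem~\ref{mthm:small}}
Take the cascade of Theorem~\ref{thm:nash} with $N=0$. By Lemma~\ref{lem:compatible} and Theorem~\ref{mthm:whitney}, for small $\delta$ it is induced on $K$ by a system $\cS_\delta=(f_\delta,\eta_\delta,q_\delta)$. Write $(f^\circ_\delta,\eta^\circ_\delta,q^\circ_\delta)=\cS_\delta-\cS_\Lambda$. These functions tend to zero in $C^\infty$ as $\delta\to0$. They are supported in a fixed open ball $B(0,R)$, which we take to contain $U_\delta(K)$ as well.

For $k\geq1$, put $p_k=(2^{-k},0,\dots,0)$, $\epsilon_k=2^{-k-2}/R$ and $\hat u_k=(u-p_k)/\epsilon_k$. The balls $B_k=\{|\hat u_k|<R\}$ have disjoint closures and shrink to the origin. Define
\begin{align*}
f(u)&=\Lambda u+\sum_k\epsilon_kf^\circ_{\delta_k}(\hat u_k),\\
\eta(u)&=\tfrac12|u|^2+\sum_k\epsilon_k^2\eta^\circ_{\delta_k}(\hat u_k),\\
q(u)&=\tfrac12\Lambda u\cdot u+\sum_k\big(\epsilon_k^2q^\circ_{\delta_k}+\epsilon_kp_k\cdot f^\circ_{\delta_k}\big)(\hat u_k).
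\end{align*}
Given a small $\epsilon_*>0$, choose each $\delta_k>0$ so small that the $k$-th terms have $C^{k+1}$-norm at most $2^{-k}\epsilon_*$. Then $f,\eta,q$ are smooth, $Df$ is uniformly close to $\Lambda$, and $D^2\eta$ is uniformly close to the identity. In particular, $Df$ has distinct real eigenvalues everywhere.

On $B_k$ we have, up to additive constants,
\begin{gather*}
f=\epsilon_kf_{\delta_k}(\hat u_k),\qquad \eta=\epsilon_kp_k\cdot\hat u_k+\epsilon_k^2\eta_{\delta_k}(\hat u_k),\\
q=\epsilon_kp_k\cdot f_{\delta_k}(\hat u_k)+\epsilon_k^2q_{\delta_k}(\hat u_k).
\end{gather*}
Hence $dq=\nabla\eta\cdot df$ on $B_k$. Outside the balls, the $1$-jet of $(f,\eta,q)$ is that of $\cS_\Lambda$. So $(f,\eta,q)$ is a system.

Let $\bar u^y$ be the family that Proposition~\ref{prop:square} provides for $\cS_{\delta_k}$. By the last display, $p_k+\epsilon_k\bar u^y$ satisfies (a)--(c) for $(f,\eta,q)$, and it takes values in a compact subset of $B_k$. Every open ball centered at the origin contains some $B_k$, and Lemma~\ref{lem:cutoff} completes the proof.\qed

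\subsection{Proof of Theorem~\ref{mthm:gnl}}
Let $\Theta_\delta$ be the direct sum of the cascades of Theorem~\ref{thm:nash} with $N=0,20,40$. It is a cascade in $\R^{123}$ with distinct speeds, and $U_0$ consists of three proper embeddings. Apply Proposition~\ref{prop:gnl} with an open ball $B$ containing $0$ and $U_0(K)$. We obtain $\psi$ on $\R^{369}$, such that $\cS_\psi$ is strictly hyperbolic and genuinely nonlinear on the closure of the convex set $\cU=B\times\{|z|<r\}$.

Regard $\Theta_\delta$ as a cascade in $\R^{369}$ by appending zeros. By Proposition~\ref{prop:gnl}(1), $\cS_\psi$ induces $\Theta_0$. Theorem~\ref{mthm:whitney} gives systems $\cS_\delta$ that induce $\Theta_\delta$ on $K$ and converge smoothly to $\cS_\psi$. For small $\delta>0$, the system $\cS_\delta$ is strictly hyperbolic and genuinely nonlinear on $\cU$, and $U_\delta(K)\subset\cU$. Proposition~\ref{prop:square} and Lemma~\ref{lem:cutoff} now give a branching datum in $\cU$.\qed

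\subsection{Proof of Theorem~\ref{mthm:periodic}}
Let $\Sigma=(\R/2\pi\Z)^2$ with coordinates $(t,x)$, and let $\cG$ be the span of $\cos$ and $\sin$. Take ten consecutive integers $\lambda_j$. Two distinct points of $\Sigma$ are separated modulo $2\pi$ by at least five of the phases $x-\lambda_jt$. A nonzero tangent vector is annihilated by at most one of the forms $dx-\lambda_jdt$. We apply Lemma~\ref{lem:generic} to the pairs of distinct points, with $d=4$, and to the unit tangent bundle, with $d=3$. It follows that $(G_j(x-\lambda_jt))_j$ embeds $\Sigma$ for almost all $G_j\in\cG$.

Do this for three disjoint blocks of integers, and let $U:\Sigma\to\R^{30}$ be the resulting map. Then $U_t+\Lambda U_x=0$. Apply Proposition~\ref{prop:gnl} with a ball containing $U(\Sigma)$. By its first assertion, $u=(U,0)$ solves $\cS_\psi$.

Finally, $u(kt,kx)$ converges weakly to the mean of $u$. Its $L^1$-distance from that mean over a period is positive and does not depend on $k$, so no subsequence converges strongly.\qed

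\end{document}
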